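\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
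\DeclareMathOperator{\Exp}{Exp}

\title[Rigid local systems and integrality]{Rigid local systems with arbitrary monodromy at infinity and integrality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be the complement of a strict normal crossings divisor in a compact K\"ahler manifold, and let $G$ be a connected reductive group. We show that an irreducible rigid $G$-local system on $X$ is integral over the ring generated by the values of its abelianization and the eigenvalues of its local monodromies. Neither cohomological rigidity nor quasi-unipotence is assumed. In particular, Simpson's integrality conjecture holds on smooth, and even on normal, quasiprojective varieties. When the prescribed data are algebraic, integral points are Zariski dense in every component of the Betti moduli space. The argument uses a pluriharmonic map to a building to deform a $p$-adic local system over the multiplicative group.
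\end{abstract}
\maketitle

\section{Introduction}

Let $\bar X$ be a compact connected K\"ahler manifold, $D\subset \bar X$ a strict normal crossings divisor, $X=\bar X\setminus D$ and $\Gamma=\pi_1(X)$. Every smooth connected quasiprojective complex variety arises in this way. Let $G\subset GL(r)$ be a connected reductive group. A representation $\rho:\Gamma\to G(\C)$ is {\it irreducible} if its image lies in no proper parabolic subgroup. We write $\rho^{\rm ab}$ for its composite with $G\to G/[G,G]$.

A representation is {\it integral over} a subring $A\subset\C$ if the eigenvalues of all elements of its image are integral over $A$. This is independent of the embedding of $G$. For $\rho$ irreducible and $A=\Z$ it is the usual notion: $\rho$ is conjugate to a representation over the integers of a number field (see \cite{Bas80} for $GL(r)$, and \cite[Lem.~2.4]{Lar95}, \cite[Prop.~3.1]{KP20} in general).

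Let $\varpi:M\to\bar X$ be the real oriented blow-up along the components of $D$. It is a compact manifold with corners whose interior is $X$. We fix finitely many connected closed analytic subsets $Z_j\subset\bar X$ such that each component of $D$ meets one of them. Let $\Gamma_j\subset\Gamma$ be the image of $\pi_1(\varpi^{-1}Z_j)$. In the {\it standard case}, the $Z_j$ are smooth points of $D$, one on each component, so $\Gamma_j$ is generated by a loop around that component.

Let $\sM(\rho)$ be the Betti moduli space of irreducible representations $\rho'$ such that $\rho'^{\rm ab}=\rho^{\rm ab}$ and $\rho'|_{\Gamma_j}$ is conjugate to $\rho|_{\Gamma_j}$ for every $j$. We call $\rho$ {\it rigid} if it is an isolated point of $\sM(\rho)$. In the standard case, it is {\it cohomologically rigid} if this point is also reduced.

Simpson's integrality conjecture (\cite{Sim92}; see \cite{EG18} for the quasiprojective formulation) concerns the standard case. It predicts that a rigid $\rho$ with finite abelianization and quasi-unipotent local monodromies is integral over $\Z$. Our main result is the following.

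\begin{thm}\label{thm:int}
Let $\rho:\Gamma\to G(\C)$ be irreducible and rigid, and let $A\subset\C$ be any subring. If $\rho^{\rm ab}$ and the $\rho|_{\Gamma_j}$ are integral over $A$, then $\rho$ is integral over $A$.
\end{thm}

The condition on $A$ is clearly necessary. The freedom in the choice of the $Z_j$ yields the same statement on normal varieties (Corollary~\ref{cor:normal}).

Simpson's conjecture was proved by Katz \cite{Kat96} on open subsets of the projective line, and by Corlette and Simpson \cite{CS08} in rank two. Esnault and Groechenig \cite[Thm.~1.1]{EG18} proved it for cohomologically rigid local systems, and Klevdal and Patrikis \cite{KP20} extended their theorem to reductive groups. Rigid local systems need not be cohomologically rigid \cite{dJEG22}. Without any rigidity, de Jong and Esnault \cite{dJE24} found $\ell$-adic integral points in Betti moduli spaces, but on a component which is not controlled. The proofs in \cite{EG18,KP20,dJE24} use $\ell$-adic companions, and require $X$ to be algebraic and the local monodromies to be quasi-unipotent.

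Theorem~\ref{thm:int} is a consequence of a statement about all of $\sM(\rho)$. For $\rho$ defined over a field $F$, a {\it $\G_m$-family through $\rho$} is a representation $\rho_t:\Gamma\to G(F[t,t^{-1}])$ such that $\rho_1=\rho$, $\rho_t^{\rm ab}=\rho^{\rm ab}$, and each $\rho_t|_{\Gamma_j}$ is conjugate to $\rho|_{\Gamma_j}$ under $G(F[t,t^{-1}])$.

\begin{thm}\label{thm:all}
Let $\rho:\Gamma\to G(\C)$ be irreducible, with $\rho^{\rm ab}$ and the $\rho|_{\Gamma_j}$ integral over $A$.
\begin{itemize}
\item[1)] If $\rho$ is not integral over $A$, there is a $\G_m$-family through $\rho$ with non-constant character.
\item[2)] Assume that $A\subset\bar\Q$ and that the conjugacy classes of the $\rho|_{\Gamma_j}$ are defined over $\bar\Q$ (the latter is then automatic in the standard case). Then the points which are integral over $A$ are Zariski dense in $\sM(\rho)$.
\end{itemize}
\end{thm}

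Coccia and Litt \cite{CL25} conjecture that integral points are dense already over a single number field, and prove this for $SL(2)$ and $PGL(2)$. The preprint \cite{Ope26} treats $SL(r)$ on curves. We obtain density over $\bar\Z$ (see Remark~\ref{rmk:CL}), but we do not bound the number field. Nor do we prove that rigid local systems are of geometric origin.

Both theorems come from the following $p$-adic statement.

\begin{thm}\label{thm:padic}
Let $K$ be a finite extension of $\Q_p$ and $G$ be split over $K$. Let $\rho:\Gamma\to G(K)$ be irreducible over $\bar K$, with $\rho^{\rm ab}$ and the $\rho|_{\Gamma_j}$ bounded. Let $S\subset\Gamma$ be finite and $\epsilon>0$. Then there are a $\G_m$-family $\rho_t$ through $\rho$ over $\bar K$ and $t_0\in\bar K^\times$ such that the eigenvalues of the $\rho_{t_0}(\gamma)$, $\gamma\in S$, have absolute value at most $1+\epsilon$.
\end{thm}

We sketch the proof for $SL(r)$. By Gromov and Schoen \cite{GS92}, the local system carries a pluriharmonic norm. Near a general point there is an orthogonal flat basis with norms $e^{-\re f_i}$, where the $f_i$ are the branches of a multivalued holomorphic function. We take a non-real number $\tau$ close to $-1$ and approximate a large multiple of $\re(\tau f)$ by a function $h$ with integral periods. We would like to twist the $i$-th basis vector by $t^{h_i}$, since for a suitable $|t|$ the norm would then be almost flat.

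This twist is defined only up to errors of norm less than $1$. We remove the errors by successive approximation, prescribing the behaviour at $t=0$, $1$ and $\infty$. Since $\tau$ is not real, the differentials of $\re(f_i-f_j)$ and $h_i-h_j$ are independent where $df_i\neq df_j$. This yields flows which show that the obstruction group vanishes. Where branches meet, $h$ has to be modified first. This is done in Section~\ref{sec:h}.

The forms $df_i$ and their spectral cover are classical tools \cite{GS92,Ktz97,Eys04,BDDM22}. The idea of twisting on the spectral cover after choosing a phase comes from non-abelianization along spectral networks \cite{GMN13}, which was related to buildings in \cite{KNPS15}. Gluing two discs in the variable $t$ is modelled on Deligne's description of twistor lines \cite{Sim97}.

\section{The pluriharmonic map and its cameral cover}\label{sec:harm}

In Sections~\ref{sec:harm}--\ref{sec:def} we are in the situation of Theorem~\ref{thm:padic}. Until the last step of its proof, $G$ is semisimple. We fix a Chevalley model and a closed embedding $G\subset SL(r)$ over $\Z$ for which a split maximal torus $T$ is diagonal. Let $\fg$, $\Phi$, $W$, $\Lambda$ be the Lie algebra, the roots, the Weyl group and the cocharacter lattice. We give $\fa=\Lambda\otimes\R$ a $W$-invariant scalar product.

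Let $\sB=G(K)\cdot\fa$ be the Bruhat--Tits building. To $a\in\fa$ we attach the norm on $K^r$ for which the standard basis is orthogonal and a basis vector of weight $\mu$ has norm $e^{-\mu(a)}$. This extends to an equivariant map from $\sB$ to the set of norms. It is injective because any two points lie in an apartment.

Let $V$ be the rank $r$ local system on $M$ defined by $\rho$. We also write $\fg\subset\End V$ for the adjoint local system. A {\it frame} is a local flat trivialization of the underlying $G(K)$-local system. A section of the flat bundle with fibre $\sB$ defines norms $\|\cdot\|_z$ on $V$, and operator norms on $\End V$.

The fundamental group of a fibre of $\varpi$ is generated by commuting loops, each conjugate into some $\Gamma_j$. So its image under $\rho$ is bounded and fixes a point of $\sB$. We take barycentres of the resulting local flat sections, with weights given by a smooth partition of unity on $\bar X$. This gives a section which is Lipschitz for a metric on $\bar X$. It thus has finite energy for a K\"ahler metric of Poincar\'e type on $X$, which is complete and of finite volume. As $\rho$ is irreducible, it fixes no point at infinity of $\sB$.

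Under these conditions there is a locally Lipschitz harmonic section $u$ of finite energy \cite[\S\S2.1--2.2]{KS97}. Outside a closed subset of Hausdorff codimension at least $2$, every point of $X$ is {\it regular}: in some frame, $u$ is locally a map $a$ to $\fa$ \cite[Thm.~6.4]{GS92}. This map $a$ is pluriharmonic \cite[Thm.~7.3]{GS92}. See also \cite[Thms.~1.1, 1.3]{BDM24}.

Let $\sT=T_{\bar X}(-\log D)$. Its elements will be called {\it vectors}, and those in the kernel of $\sT\to T_{\bar X}$ {\it vertical}. In local coordinates, $\sT$ has a basis consisting of the $z_i\partial_{z_i}$ for the branches $z_i=0$ of $D$, and of the remaining $\partial_{z_k}$. We extend a vector to the field with constant coefficients in this basis. Its flow lifts to $M$.

\begin{lemma}\label{lem:Y}
The $W$-orbits of the holomorphic forms $2\partial a$ extend to a closed analytic subset $Y$ of the total space of $\fa_\C\otimes\sT^\vee$, and $\pi:Y\to\bar X$ is the quotient by $W$. Every $y\in Y$ kills the vertical vectors. The section $u$ extends continuously to $M$ and is flat along the fibres of $\varpi$. It has finite length along subanalytic paths, uniformly in a subanalytic homotopy.
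\end{lemma}

\begin{proof}
Let $Q$ be a $W$-invariant homogeneous polynomial of degree $k>0$ in the components of $2\partial a$. It is a well defined holomorphic function on the regular points of a punctured polydisc. It is locally bounded on $X$, so it extends across the singular set.

On almost every punctured $z_i$-disc, consider the mean of $|Q|^{2/k}$ over the circle $|z_i|=e^{-s}$. It is convex in $s$, and integrable against $ds/s^2$ since the energy is finite. Hence it is bounded, and $Q$ extends across $D$. This defines $Y$. If $Q$ involves only the component on $z_i\partial_{z_i}$, the mean is integrable against $ds$, so $Q$ vanishes on $z_i=0$. Thus $y(z_i\partial_{z_i})=O(|z_i|^{c})$ with $c=1/|W|$.

Since $da=\re y$, the map $u$ is Lipschitz in the coordinates $|z_i|^c$, $\arg z_i$, $z_k$, with constant $O(|z_i|^c)$ in $\arg z_i$. The remaining assertions follow.
\end{proof}

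For $y\in Y$ let $\Phi_y=\{\alpha\in\Phi:\alpha(y)=0\}$. This is the root system of a Levi subgroup $G_y\supset T$, whose Weyl group $W_y$ is the stabilizer of $y$. Let $T_y$ be the connected centre of $G_y$ and $\fa_y=\fa^{W_y}$. Over a small neighbourhood of $\pi(y)$, let $Y(y)$ be the connected component of $Y$ containing $y$. Then $\Phi_{y'}\subset\Phi_y$ for $y'\in Y(y)$.

A continuous subanalytic function $\phi$ on an open subset of $Y$ is called $C^1$ if there is a continuous family $d\phi$ of $\R$-linear forms on $\pi^*\sT$ with the following property. Along every subanalytic arc, at all but finitely many parameters, the derivative of $\phi$ is $d\phi(\xi)$ for every vector $\xi$ which lifts the velocity of the projected arc. In particular $d\phi$ kills the vertical vectors. Subanalytic functions on $\bar X$ which are $C^1$ in the usual sense qualify. From now on, cut-off functions and Hermitian metrics are taken of this kind.

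\begin{lemma}\label{lem:f}
Near $y\in Y$ there is a unique $C^1$ function $f$ with values in $\fa_\C$ such that $f(y)=0$ and $df$ at $y'$ equals $y'$. It is $W_y$-equivariant, its graph is analytic, and it is locally constant on each $\pi^{-1}(Z_j)$.
\end{lemma}

\begin{proof}
Take a resolution $Y'\to Y$ on which the preimage of $D$ has normal crossings. The tautological form pulls back to a closed logarithmic form $\theta$. It is holomorphic because $y(z_i\partial_{z_i})$ vanishes where $z_i$ does. At a general point of an arc in $Y'$, the velocity lifts to a logarithmic vector. Hence the value of $\theta$ on it is $y'(\xi)$, with $\xi$ as in the definition above, and depends only on the image of the arc in $Y$.

So $\theta$ has a primitive near the fibre over $y$ which vanishes on this fibre. The difference of its two pull-backs to $Y'\times_YY'$ is constant along arcs, hence zero over a neighbourhood of $y$. The primitive therefore descends to the required $f$. Uniqueness is clear and implies equivariance.

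Since $\rho(\Gamma_j)$ is bounded, there is a flat section $o$ of the bundle of buildings near $\varpi^{-1}Z_j$. The functions $\operatorname{dist}(u,o)^2$ and, locally, $\operatorname{dist}(u,o)^2-|\re f|^2$ are continuous on $\bar X$. Near a regular point they are convex functions of $a$, by the CAT(0) inequality, hence plurisubharmonic. They remain so across the singular set, being locally Lipschitz on $X$, and then across $D$. The first is therefore constant on $Z_j$. If $\pi(y)\in Z_j$, it follows that $-|\re f|^2$ is plurisubharmonic on $Z_j$ near $\pi(y)$, where it is maximal. So $\re f$, and hence $f$, vanishes on $\pi^{-1}(Z_j)$ near $y$.
\end{proof}

By equivariance, $\alpha f$ vanishes at the points $y'$ with $\alpha(y')=0$. So for $\alpha\in\Phi_{y'}$ the normalizations of $\alpha f$ at $y$ and at $y'$ agree.

A frame $e$ on an open set $U\subset M$, over which $Y(y)$ is defined, is {\it adapted to $y$} if the following holds. Near each regular point of $U$ there is a frame in $eG_y(K)$ in which $u$ is a map $a$ to $\fa$ with $2\partial a\in Y(y)$. An adapted frame has two properties.
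\begin{itemize}
\item[(A1)] $u(U)$ lies in the closed subcomplex $G_y(K)\fa$. In particular, the $T_y$-weight decompositions of $V$ and $\fg$ are orthogonal on $U$.
\item[(A2)] Let $w\neq0$ be a flat section of $V$ or $\fg$ of $T_y$-weight $\beta$. Almost everywhere, $-d\log\|w\|=\re\mu(y')$ for some $y'\in Y(y)$ and some $T$-weight $\mu$ of $V$, resp.\ $\fg$, which restricts to $\beta$.
\end{itemize}
By continuity, (A2) bounds the growth of $\|w\|$ along every flow line in $U$.

The next lemma is a form, valid up to the boundary, of the local product structure in \cite[\S\S5--6]{GS92}. We call an automorphism $n$ of $V$ {\it small at $z$} if $\|n-1\|_z<1$. It is then an isometry near $z$.

\begin{lemma}\label{lem:frames}
Let $z\in M$ and $y\in Y$ lie over the same point of $\bar X$.
\begin{itemize}
\item[1)] There is a frame adapted to $y$ near $z$. If $e_0$ is adapted to $y_0$ near $z$ and $y\in Y(y_0)$, it can be taken in $e_0G_{y_0}(K)$.
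\item[2)] Two frames adapted to $y$ near $z$ are related by $e'=nel$, with $n$ small at $z$ and $l\in G_y(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\Phi_y\neq\Phi$. Choose a vector $\xi$ such that no root outside $\Phi_y$ vanishes on $v=\re y(\xi)$. A frame decomposes $V$ into the eigenspaces $V_c$ of $v$, with projectors $q_c$. Let $4\eta$ be the smallest gap between the eigenvalues $c$. Shrink $Y(y)$ so that $|\re\mu(y')(\xi)-\mu(v)|\le\eta$ on it for all weights $\mu$ of $V$. Call a frame {\it good} on a segment of a flow line of $\xi$ if, along it, the $V_c$ are orthogonal and $-\log\|w\|$ has slopes in $[c-\eta,c+\eta]$ for $0\ne w\in V_c$. Adapted frames are good.

Let $e,e'$ be good on the same segment. For $c\neq c'$, the function $\log\|q'_{c'}q_c\|$ is $\le0$. Unless it is $-\infty$, it is monotone with slopes at least $2\eta$ in absolute value. Hence it is negative at interior points, and there $J=\sum q'_cq_c$ is small. Since $J$ carries $V_c$ to $V'_c$, block Gaussian elimination of $J$ gives
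\begin{equation}\label{eq:LU}
e'=n_1n_2\,e\,l .
\end{equation}
Here $l$ is block diagonal, and $n_1,n_2$ are small and block unipotent of opposite types. We choose the order so that the norms of the blocks of $n_1-1$ increase with time. The three factors lie in $G$, because the big cell of $G$ attached to $v$ is the intersection of $G$ with that of $GL(r)$ \cite[Prop.~2.1.8]{CGP15}. So $l\in G_y(K)$. This proves 2).

Suppose now that $e$ and $e'$ are good on overlapping segments, $e$ on the earlier one, and apply \eqref{eq:LU} inside the overlap. At earlier times $n_1$ stays small, so $n_1e$ is good. The element $n_1n_2n_1^{-1}$ is block unipotent for $e'$ and stays small at later times. So $n_1e=(n_1n_2n_1^{-1})^{-1}e'l^{-1}$ is good at later times too. Thus good frames can be glued, and every compact segment of regular points near $z$ has a good frame.

Fix a small $s_0>0$. By the bound on the Hausdorff dimension, the points whose flow line is regular for times in $[-s_0,s_0]$ are dense near $z$. Let $U$ be so small a neighbourhood of $z$ that, at equal times, the norms on two lines issued from $U$ differ by a factor at most $\exp(\eta s_0/2)$. Let $e,e'$ be good on two such regular lines. Consider $q'_{c'}:V_c\to V'_{c'}$ for $c\ne c'$, with the source normed along the first line and the target along the second. Its norm is at most $\exp(\eta s_0/2)$ at both ends, hence at most $\exp(-3\eta s_0/2)$ at time $0$. So $J$ is small on all of $U$. Therefore $e$ is good on the part of the second line inside $U$. By density, it is good on every segment in $U$.

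Near a regular point of $U$, take a frame $e'$ in which $u$ is a map $a$ to $\fa$ with $2\partial a\in Y(y)$. It is good, so \eqref{eq:LU} holds. Since $n_1n_2$ fixes $u$ near this point, $u$ is also given by $a$ in the frame $el$. So $e$ is adapted. Given $e_0$, the whole argument can be carried out with frames in $e_0G_{y_0}(K)$.
\end{proof}

\section{Functions with integral periods on the cameral cover}\label{sec:h}

Let $\sE$ be the sheaf on $\bar X$ of $W$-equivariant $C^1$ maps $Y\to\fa$. Let $\sL\subset\sE$ be the subsheaf of locally constant maps to $\Lambda$; its stalk at $\pi(y)$ is $\Lambda\cap\fa_y$. A {\it function with integral periods} is a global section $h$ of $\sE/\sL$. Its local lifts to $\sE$ are its {\it determinations}. For $\alpha\in\Phi_y$, the germ of $\alpha h$ at $y$ does not depend on the determination. We call $h$ {\it central} if all these germs vanish. Near $y$, a determination of a central $h$ is then a function on $\bar X$ with values in $\fa_y$.

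Let $X_m\subset\bar X$ be the closed analytic set over which $\rk\Phi_y\ge m$. Let $m_0$ be the generic rank, and $X^\circ=X\setminus X_{m_0+1}$. Outside $X_{m_0+1}$, the system $\Phi_y$ is locally constant, $\pi$ is a covering, and every $h$ is central.

\begin{proposition}\label{prop:h}
Let $\tau_1\in\C\setminus\R$ and $\eta_1>0$. There are an integer $N\ge1$ and a function $h^0$ with integral periods which is locally constant on each $\pi^{-1}(Z_j)$, satisfies $|N^{-1}dh^0-\re(\tau_1y)|\le\eta_1$, and has the following property.

There are central functions $h^+,h^-$ with integral periods for which the $h^\pm-h^0$ are arbitrarily small global sections of $\sE$, supported arbitrarily close to $X_{m_0+1}$, and for which the following holds.
\begin{itemize}
\item[(F)] For $y\in Y$, $\alpha\notin\Phi_y$, $n\in\Z$ and either sign, there is a vector $\xi$ with $\re\alpha(y)(\xi)>0$ whose forward flow preserves the set $\{\pm(\alpha h^\pm+n)\ge0\}$ near $\pi(y)$.
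\end{itemize}
\end{proposition}

\begin{proof}
{\it Construction of $h^0$.} The local functions $\re(\tau_1f)$ define a section of $\sE/\sL_\R$, and so a class in $H^1(\bar X,\sL_\R)=H^1(\bar X,\sL)\otimes\R$. Write this class as $\sum c_k\nu_k$, with the $\nu_k$ rational and the $c_k\in\R$ linearly independent over $\Q$. By Lemma~\ref{lem:f} it vanishes on $Z=\bigcup Z_j$. Hence each $\nu_k$ vanishes on $Z$, and on a neighbourhood of $Z$. A partition of unity on $\bar X$ gives central sections $\chi_k$ of $\sE/\sL_\R$, of class $\nu_k$ and locally constant near $Z$. For rational $c'_k$ close to $c_k$ and a suitable $N$, the section
\[
N\Big(\re(\tau_1f)+\sum(c'_k-c_k)\chi_k\Big)
\]
has integral class. It thus lifts to a function $h^0$ with integral periods.

Let $(h,\tau_0)$ be either $(h^0,N\tau_1)$ or $(-h^0,-N\tau_1)$. If the $c'_k$ are close enough to the $c_k$, the following two conditions hold.
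\begin{itemize}
\item[(L)] Near each $y$ there is a $C^1$ function $\tau$ on $\bar X$, with values in the segment $[\tau_0,1]$, such that $\alpha h=\re(\tau\,\alpha f)$ for all $\alpha\in\Phi_y$.
\item[(T)] For $\alpha\notin\Phi_y$ there is a vector $\xi$ at $\pi(y)$ with $\re\alpha(y)(\xi)>0$ and $d(\alpha h)(\xi)>0$.
\end{itemize}
Indeed, (L) holds with $\tau=\tau_0$. Condition (T) holds for $\re(\tau_0f)$ since $\tau_0$ is not real. The $d(\alpha\chi_k)$ vanish on a neighbourhood of $\{\alpha(y)=0\}$, and on its compact complement (T) is an open condition.

We shall modify $h$ to a central function $h'$ satisfying (F) with the sign $+$. The two choices of $h$ then give $h^+$ and $-h^-$. All modifications will be as small, and as close to $X_{m_0+1}$, as we wish.

\medskip
{\it Tubes.} Let $m>m_0$. For $y$ over $X_m\setminus X_{m+1}$, put $\Psi=\Phi_y$ and let $P$ be the orthogonal projection of $\fa$ onto $\fa_y^\perp$. The germs of $Pf$ and $Ph$ at $y$ are well defined, and compatible as $y$ varies. So $\Psi$, $P$, $Pf$ and $Ph$ extend $W$-equivariantly over a neighbourhood of $X_m\setminus X_{m+1}$, with $\Psi$ and $P$ locally constant. There $\Phi_y\subset\Psi$, with equality exactly over $X_m$. The $Q_k=\sum_{\alpha\in\Psi}\alpha(y)^k$ are holomorphic sections of ${\rm Sym}^k\sT^\vee$ on this neighbourhood. Put
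\[
\sigma=\Big(|Pf|^2+\Big(\sum_{k=1}^{|\Phi|}|Q_k|^2\Big)^2\Big)^{1/2}.
\]
This is a function on the base with zero set $X_m$, and
\begin{equation}\label{eq:sigma}
|Pf|\le\sigma,\qquad d\sigma\to0\ \text{ and }\ d(Pf)\to0\ \text{ on approaching }X_m .
\end{equation}
Given an open set $O\supset X_{m+1}$, a {\it tube relative to $O$} is an open subanalytic set $\sN\supset X_m\setminus O$ whose closure lies in this neighbourhood and avoids $X_{m+1}$. Then $X_m\cap\partial\sN\subset O$.

\medskip
{\it Step 1: we achieve $\tau=1$ in {\rm(L)}, keeping {\rm(T)}.} Let $O$ be the open set of points over which (L) holds with $\tau=1$. It contains the complement of $X_{m_0+1}$. By descending induction on $m$, assume $O\supset X_{m+1}$, and take a tube $\sN$ relative to $O$. Let $b:\R_{\ge0}\to[0,1]$ be a cut-off function which is $0$ near $0$, is $1$ on $[\epsilon_1,\infty)$, and satisfies $s|b'(s)|\le\eta$. Such functions exist for all $\epsilon_1,\eta>0$. On $\sN$, replace $h$ by
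\[
h+(1-b(\sigma))\,(\re Pf-Ph).
\]
For small $\epsilon_1$, the correction vanishes near $\partial\sN$. Its support is covered by finitely many fixed compact subanalytic sets near which $Ph=\re(\tau Pf)$, with $\tau$ as in (L). So (L) persists with $\tau'=1+b(\sigma)(\tau-1)$, and the new set $O$ contains the old one and $X_m$. By \eqref{eq:sigma}, the correction tends to $0$ in $C^1$ with $\epsilon_1$. By compactness, (T) persists for $\alpha\notin\Psi$.

Let $\alpha\in\Psi$ and $F=\alpha(Pf)$. Let $\zeta\in\C$ satisfy $\re\zeta=\re(\tau_0\zeta)=1$. We claim that there is a constant $C$ such that, at each point with $\sigma\le1/C$ and $F\ne0$, some vector $\xi_0$ satisfies
\begin{equation}\label{eq:euler}
dF(\xi_0)=F,\quad |d\sigma(\omega\xi_0)|\le C\sigma,\quad |d\tau(\omega\xi_0)|\le\frac1{3|\zeta|}\qquad(\omega\in\C,\ |\omega|=1).
\end{equation}
Otherwise the curve selection lemma gives an arc $y(s)$, with $F\neq0$ for $s>0$ and $\sigma\to0$ as $s\to0$, along which \eqref{eq:euler} fails for some $C(s)\to\infty$. After reparametrization, $y(s)$ and $Pf(y(s))$ are analytic at $s=0$. Let $\xi(s)$ lift $s$ times the velocity, with component $0$ on those $z_i\partial_{z_i}$ for which $z_i$ vanishes on the arc. Then $\xi(s)$ converges to a vertical vector, so $d\tau(\omega\xi(s))\to0$. The ratio $dF(\xi(s))/F$ tends to the order of vanishing of $F$, which is at least $1$. Since $d(Pf)$ and $dQ_k$ are $\C$-linear, their values on $\omega\xi(s)$ are $O(|Pf|)$ and $O(|Q_k|)$. Hence $d\sigma(\omega\xi(s))=O(\sigma)$. Rescaling $\xi(s)$ gives a contradiction, which proves the claim.

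Choose $\eta$ with $3\eta C|\zeta||\tau_0-1|\le1$, and $\epsilon_1\le1/C$. At a point with $\sigma\le\epsilon_1$ and $\alpha(y)\neq0$, take $\xi=\zeta\xi_0/F$ if $F\ne0$, and any $\xi$ with $dF(\xi)=\zeta$ if $F=0$. Then $\re\alpha(y)(\xi)=1$ and
\[
d\big(\re(\tau'F)\big)(\xi)=\re(\tau'\zeta)+\re\big(F\,d\tau'(\xi)\big)\ge1-\tfrac23 .
\]
So (T) persists, which completes Step 1.

\medskip
{\it Step 2: we make $h$ central.} For $m=\rk G,\dots,m_0+1$ in turn, we choose $\epsilon_m>0$ and a tube $\sN_m$, with data $\Psi_m,P_m,\sigma_m$, relative to
\[
O_m=\bigcup_{l>m}\{x\in\sN_l:\sigma_l(x)<\epsilon_l\}.
\]
Put $C_m=\{x\in\bar\sN_m:\sigma_m(x)\le2\epsilon_m\}$. The following hold near $X_m$, hence for $\epsilon_m$ small.
\begin{itemize}
\item[(a)] Over $C_m$, $P_mh=\re P_mf$ and $|\alpha(P_mf)|<1/(1+\rk G)$ for all $\alpha\in\Phi$.
\item[(b)] Over $C_m\cap C_l$ with $l>m$, $\Psi_m\subset\Psi_l$ and $P_mf=P_m(P_lf)$.
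\item[(c)] $C_m\cap\partial\sN_m\subset O_m$.
\end{itemize}
Now let $b:\R\to[0,1]$ be a cut-off function with zero set $(-\infty,1]$, equal to $1$ on $[2,\infty)$. Put $b_m=b(\sigma_m/\epsilon_m)$ on $\bar\sN_m$. Elsewhere put $b_m=1$ and $\Psi_m=\emptyset$. Define
\begin{align*}
h'&=h-\sum_m\Big(\prod_{l>m}b_l\Big)(1-b_m)\re P_mf,\\
k_\alpha&=\alpha h-\sum_{m:\,\alpha\notin\Psi_m}\Big(\prod_{l>m,\ \alpha\notin\Psi_l}b_l\Big)(1-b_m)\re\alpha(P_mf).
\end{align*}
If $\alpha\in\Psi_l$ at a point over $C_l$, we use the determination $\alpha h=\alpha(P_lh)$ near this point. Then (a) and (b) give
\begin{equation}\label{eq:factor}
\alpha h'=k_\alpha\prod_{l:\,\alpha\in\Psi_l}b_l .
\end{equation}

Let $E\subset Y\times\Phi$ be the open set of pairs $(y,\alpha)$ such that $\pi(y)\in\sN_l$, $\sigma_l<\epsilon_l$ and $\alpha\in\Psi_l$ for some $l$. By (c), $h'$ is $C^1$, and so is $k_\alpha$ near every pair outside $E$. By \eqref{eq:factor}, $\alpha h'$ vanishes on $E$. Over $X_{m_0+1}$, the set $E$ contains all pairs with $\alpha\in\Phi_y$. So $h'$ is central.

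Call $l$ {\it active} at $(y,\alpha)\notin E$ if $\alpha\in\Psi_l$ and $\sigma_l=\epsilon_l$ there. We show that the $\epsilon_m$ can be chosen so that:
\begin{itemize}
\item[(T$'$)] For $(y,\alpha)\notin E$ with $\alpha\notin\Phi_y$, there is $\xi$ with $\re\alpha(y)(\xi)>0$ and $dk_\alpha(\xi)>0$ such that, if $k_\alpha(y)\le0$, also $d\sigma_l(\xi)<0$ for all active $l$.
\end{itemize}
We prove this at each stage, with $E$ and $k_\alpha$ formed from the indices chosen so far. At the start it is (T). At stage $m$, only pairs over $\bar\sN_m$ are affected. Those outside $E$ with $\alpha\notin\Psi_m$ form a compact set. On it (T$'$) is an open condition, and by \eqref{eq:sigma} the change of $k_\alpha$ tends to $0$ in $C^1$ with $\epsilon_m$.

For $\alpha\in\Psi_m\setminus\Phi_y$, the function $k_\alpha$ does not change. Near $X_m$ it equals $\re\alpha(P_mf)$, by (a) and (b). It suffices to show that wherever $k_\alpha\le0$ and $\sigma_m$ is small, we can add the requirement $d\sigma_m(\xi)<0$ to the previous stage of (T$'$). If not, the curve selection lemma gives an arc of counterexamples along which $\sigma_m$ tends to $0$ with negative derivative, the active indices $l>m$ are constant, and $k_\alpha$ is monotone. As $k_\alpha\le0$ tends to $0$, it is non-decreasing. So a lift $\xi_1$ of the velocity satisfies
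\[
\re\alpha(y)(\xi_1)=dk_\alpha(\xi_1)\ge0,\qquad d\sigma_m(\xi_1)<0,\qquad d\sigma_l(\xi_1)=0\quad(l>m\text{ active}).
\]
Adding to $\xi_1$ a small positive multiple of the vector from the previous stage satisfies all the requirements. This is a contradiction, and (T$'$) follows.

It remains to verify (F) for $h'$. If $(y,\alpha)\in E$ or $\alpha h'(y)+n\ne0$, the set $\{\alpha h'+n\ge0\}$ is empty or everything near $\pi(y)$. Otherwise take $\xi$ from (T$'$). If there is no $l$ with $\pi(y)\in C_l$ and $\alpha\in\Psi_l$, then $\alpha h'=k_\alpha$ increases along the flow. If there is one, then $n=0$ by (a), and by \eqref{eq:factor} the set is locally
\[
\{k_\alpha\ge0\}\cup\bigcup_{l\text{ active}}\{\sigma_l\le\epsilon_l\}.
\]
This is everything if $k_\alpha(y)>0$. If $k_\alpha(y)\le0$, each member of the union is preserved along the lifts to $Y$ of the forward flow lines.
\end{proof}

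\section{Proof of Theorem~\ref{thm:padic}}\label{sec:def}

We fix $h^0,h^+,h^-$ as in Proposition~\ref{prop:h}; the parameters are specified at the end. Let $R=K\langle t,t^{-1}\rangle$ be the ring of Laurent series whose coefficients tend to $0$. We extend the norms to $\End V\otimes R$ by taking the maximum over the coefficients. We regard $G(R)$ and $\fg\otimes R$ as locally constant subsheaves of $\End V\otimes R$.

Choose a frame in which $u(z)\in\fa$. Let $x_\alpha$ be the root subgroups, $X_\alpha$ their tangent vectors, and $(\lambda_k)$ a basis of $\Lambda$. For $w=\sum c_\alpha X_\alpha+\sum c_k\lambda_k\in\fg\otimes R$ with $\|w\|_z<1$, put, in a fixed order,
\[
\Exp(w)=\prod_{\alpha<0}x_\alpha(c_\alpha)\prod_k\lambda_k(1+c_k)\prod_{\alpha>0}x_\alpha(c_\alpha).
\]

\begin{lemma}\label{lem:exp}
$\Exp$ is a bijection onto the set of elements of $G(R)$ which are small at $z$, and $\|\Exp(w)-1-w\|_z\le\|w\|_z^2$.
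\end{lemma}

\begin{proof}
We may extend the valued field $K$ and conjugate by $T$, and so assume $u(z)=0$. The elements of $R$ of norm $<1$ lie in the Jacobson radical of its unit ball. The lemma follows because the big cell is an open neighbourhood of the unit section in the closed subscheme $G\subset SL(r)$ over $\Z$.
\end{proof}

A {\it chart} centred at $z\in M$ consists of a point $y$ over $\varpi(z)$, a neighbourhood $U$ of $z$ with a frame adapted to $y$, and a determination of $h^0$ near $\varpi(z)$. This determines functions $h^\pm:U\to\fa_y$. Let $t^{h^\pm}$ be the formal operator which multiplies the $T_y$-weight space $V_\mu$ by $t^{\mu(h^\pm)}$.

Given a second chart, marked by primes, a section $g$ of $\End V\otimes R$ is {\it of type $\pm$} from the first chart to the second if, at every point, $t^{h'^\pm}g\,t^{-h^\pm}$ has only exponents of sign $\pm$ or zero. That is, if the coefficient of $t^n$ in $g$ has a non-zero block $V_\mu\to V'_{\mu'}$, then
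\begin{equation}\label{eq:type}
\pm\big(n+\mu'(h'^\pm)-\mu(h^\pm)\big)\ge0 .
\end{equation}
This condition is stable under composition. On $G(R)$ it is stable under inversion, as is the condition $\|g\|\le1$, because determinants are $1$. Multiplying the frame by an element of $G_y(K)$ does not change $t^{h^\pm}$. By (A1), we may do so to have $\Exp$ available at any given point of $U$.

\begin{lemma}\label{lem:start}
Given charts covering $M$, there are a finite open cover $(U_i)$, each $U_i$ lying in one of these charts, a number $\delta<1$, and sections $g_{ij}^\pm$ of $G(R)$ on $U_i\cap U_j$ with the following properties. The section $g^\pm_{ij}$ is an isometry, of type $\pm$ from chart $j$ to chart $i$, and equals $1$ at $t=1$. Moreover
\[
\|g^\pm_{ij}g^\pm_{jk}-g^\pm_{ik}\|<\delta,\qquad\|g^+_{ij}-g^-_{ij}\|<\delta .
\]
\end{lemma}

\begin{proof}
Let $z\in M$ and $\lambda\in\sL_{\varpi(z)}$. A frame adapted to some $y$ over $\varpi(z)$ turns the cocharacter $\lambda(y)$ of $T_y$ into an isometry $t^\lambda\in G(R)$. By Lemma~\ref{lem:frames}, up to small elements it is independent of the choices, multiplicative in $\lambda$, and compatible with passing to points near $z$.

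We claim that for two charts containing $z$, there are germs $g^\pm$ of type $\pm$ with $g^\pm(1)=1$ and $\|g^\pm-t^\lambda\|_z<1$, where $\lambda=h^0-h'^0$. The claim is transitive. By Lemma~\ref{lem:frames}~1) and the action of $W$, we may assume that both frames are adapted to the same $y$ over $\varpi(z)$; these changes do not affect $t^{h^\pm}$. If only the determinations differ, take $g^\pm=t^\lambda$. If only the frames differ, by Lemma~\ref{lem:frames}~2) we may assume that $e'=\Exp(w)e$ with $w\in\fg$ and $\|w\|_z<1$. Then take $g^\pm=\Exp(w)\Exp(t^{\pm k}w)^{-1}$ with $k$ large.

On a sufficiently fine cover these germs give sections on all double intersections. The two differences in the lemma have norm $<1$ at each point. Shrinking the cover, we obtain $\delta$ by compactness.
\end{proof}

In a chart, for $0<s<1$, let $\fg(s)$ be the sheaf of $w\in\fg\otimes R$ with $w(1)=0$ and $\|w\|<s$. Let $\sG(s)$ be the sheaf of $g\in G(R)$ with $g(1)=1$ and $\|g-1\|<s$. Let $\fg^\pm(s)$ and $\sG^\pm(s)$ be the subsheaves of sections of type $\pm$. For $s^2\le s'\le s$, the map $g\mapsto g-1$ induces isomorphisms
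\begin{equation}\label{eq:lin}
\sG(s)/\sG(s')\cong\fg(s)/\fg(s'),\qquad\sG^\pm(s)/\sG^\pm(s')\cong\fg^\pm(s)/\fg^\pm(s').
\end{equation}
Here both sides are viewed in the corresponding subquotient of $\End V\otimes R$. Indeed, the first isomorphism is Lemma~\ref{lem:exp}. For the second, if $w$ is of type $\pm$, so are its root components, and hence so is $\Exp(w)$. Conversely, if $\Exp(w)$ is of type $\pm$, write $w=(t^{\pm1}-1)w_1$. The terms of $w_1$ which violate \eqref{eq:type} have norm $<s'$ and can be deleted.

For $\delta s\le s'\le s$, elements $g$ with $\|g-1\|<\delta$ act trivially on these quotients by conjugation. So the $g_{ij}^\pm$ glue them to a complex of sheaves on $M$, placed in degrees $0$ and $1$:
\[
\sK(s,s')=\Big[\ \frac{\fg^+(s)}{\fg^+(s')}\oplus\frac{\fg^-(s)}{\fg^-(s')}\xrightarrow{\ (w^+,w^-)\mapsto w^+-w^-\ }\frac{\fg(s)}{\fg(s')}\ \Big].
\]
The next proposition is an elementary variant of the non-characteristic deformation lemma of \cite{KS90}. Its patching step is the one used for Wilder's theorem in \cite[II.17]{Bre97}.

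\begin{proposition}\label{prop:acyc}
If $s'/s$ is close enough to $1$, then $\HH^2(M,\sK(s,s'))=0$.
\end{proposition}

\begin{proof}
We first show that every neighbourhood $U$ of a point $z$ contains a neighbourhood $U'$ such that $\HH^*(U,\sK)\to\HH^*(U',\sK)$ is zero whenever $s'/s$ is close enough to $1$. By Lemma~\ref{lem:frames}~1), we may work in a chart centred at $z$. By (A1), $\sK$ is a direct sum over the weights $\beta$ of $T_y$ in $\fg$. For $\beta=0$ the differential is an isomorphism, since a series vanishing at $t=1$ is uniquely of the form $\sum_{n>0}w_n(t^n-1)+\sum_{n<0}w_n(t^n-1)$.

Let $\beta\ne0$. It is the restriction of a root $\alpha\notin\Phi_y$, and $\alpha(y)$ and $\alpha h^\pm$ depend only on $\beta$. Shrinking $U$ twice, we may treat the two terms of the complex separately. Condition \eqref{eq:type} holds everywhere or nowhere near $z$ for all but finitely many $n$. Hence, after division by $t^{\pm1}-1$, each term is a finite direct sum of sheaves $\sF_s/\sF_{s'}$ of the following kind. One is given a space of flat sections of $\fg_\beta\otimes R$ and an open set $\Omega$, which is either $U$ or the interior of some $\{\pm(\alpha h^\pm+n)\ge0\}$. The stalk of $\sF_s$ is the ball $\|w\|<s$ at points of $\Omega$, and is $0$ elsewhere.

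By (F), there is a vector $\xi$ with $\re\alpha(y)(\xi)>0$ whose forward flow preserves $\Omega$ near $z$. Let $\psi:U'\times[0,1]\to U$ be its backward flow for a short time. By (A2), the norms of our sections increase along $\psi$, and at time $1$ they are multiplied by at least some $c>1$. Therefore $\psi^{-1}\sF_s\subset{\rm pr}_1^{-1}\sF_s$ for all $s$, and $\psi_1^{-1}\sF_s\subset\sF_{s'}$ if $s'/s\ge1/c$. We get a map
\[
H^*(U,\sF_s/\sF_{s'})\to H^*\big(U'\times[0,1],{\rm pr}_1^{-1}(\sF_s/\sF_{s'})\big)=H^*(U',\sF_s/\sF_{s'}).
\]
Computed at time $0$ it is the restriction. Computed at time $1$ it is zero. This proves the local statement.

We now show by induction on $j$ that, for $C$ compact in an open set $U$, the map $\HH^j(U,\sK)\to\HH^j(C,\sK)$ vanishes for $s'/s$ close enough to $1$. This is trivial for $j<0$. Fix $j$ and $U$, and consider the compact subsets of $U$ having a compact neighbourhood for which the assertion holds. They include a neighbourhood of each point, so it suffices to show that they are closed under unions. Let $C_1,C_2$ have such neighbourhoods $C'_1,C'_2$. Let $C''_i$ be a compact neighbourhood of $C_i$ in the interior of $C'_i$. By Mayer--Vietoris, the restriction to $C'_1\cup C'_2$ of a class on $U$ comes from $\HH^{j-1}(C'_1\cap C'_2,\sK)$. By induction it vanishes on $C''_1\cup C''_2$. This completes the induction. Finally take $C=U=M$ and $j=2$.
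\end{proof}

We enlarge $\delta<1$ so that Proposition~\ref{prop:acyc} applies when $s'=\delta s$.

\begin{lemma}\label{lem:iter}
Start with the data of Lemma~\ref{lem:start} and $B_i=1$. For $n=1,2,\dots$ one can pass to a finite refinement of the cover, multiply the $g^\pm_{ij}$ by sections of $\sG^\pm(\delta^n)$, and multiply the $B_i$ by sections of $\sG(\delta^n)$ on $U_i$, so that afterwards
\[
\|g^\pm_{ij}g^\pm_{jk}-g^\pm_{ik}\|<\delta^{n+1},\qquad\|B_ig^-_{ij}-g^+_{ij}B_j\|<\delta^{n+1}.
\]
\end{lemma}

\begin{proof}
Before step $n$, the elements $g^\pm_{ij}g^\pm_{jk}(g^\pm_{ik})^{-1}$ lie in $\sG^\pm(\delta^n)$, and the elements $B_ig^-_{ij}(g^+_{ij}B_j)^{-1}$ lie in $\sG(\delta^n)$. All earlier corrections are within $\delta$ of $1$, so they do not change the gluing of $\sK(\delta^n,\delta^{n+1})$. By \eqref{eq:lin} and associativity, these elements form a \v Cech $2$-cocycle with values in this complex. The allowed corrections change it by the coboundary of their image. By Proposition~\ref{prop:acyc}, after refinement the cocycle is the coboundary of a cochain. After a further refinement, this cochain lifts to the required corrections.
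\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
{\it Choice of the parameters.} Represent the elements of $S$ by subanalytic loops in $X^\circ$ based at a point $z_0$. Take $\tau_1$ so close to $-1$, and $\eta_1$ so small, that
\begin{equation}\label{eq:short}
\int_\gamma\max_\mu\big|\mu(\re y+\kappa\,dh^0)\big|<\log(1+\epsilon)\qquad(\gamma\in S)
\end{equation}
for $\kappa=1/N$, where $\mu$ runs over the weights of $V$. Choose $t_0\in\bar K^\times$ with $|t_0|<1$ such that \eqref{eq:short} also holds for $\kappa=-\log|t_0|$.

On $\pi^{-1}(Z_j)$, the function $h^0$ takes finitely many values modulo $\Lambda$. So the numbers $n+\mu'(h'^0)-\mu(h^0)$ which occur there lie in finitely many cosets of $\Z$. We take $h^\pm$ so close to $h^0$ that, over the $Z_j$, inequality \eqref{eq:type} implies the same inequality for $h^0$. We also require $h^\pm=h^0$ near the loops.

We choose the charts so small that a chart which meets one of the loops, or one of the $\varpi^{-1}Z_j$, is centred on it. In the first case we ask that it lie over $X^\circ$. In the second we ask that $h^0$ be constant, with value $h^0(y)\in\fa_y$, on the part of $Y(y)$ over $Z_j$.

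\medskip
{\it Passage to the limit.} The covers in Lemma~\ref{lem:iter} are finite. So for each $z$ we can choose members $U_{i_n(z)}\ni z$ compatible with the refinement maps. Then $B_{i_n(z)}$ converges to an element $B_z$ which is small at $z$.

Let $\gamma$ be a subanalytic path from $z$ to $z'$. Cut it into pieces lying in members of the $n$-th cover, beginning with $U_{i_n(z)}$ and ending with $U_{i_n(z')}$. Let $H^\pm_n(\gamma)$ be the composite of the parallel transports of $V$ along the pieces and of the $g^\pm_{ij}$ at the junctions. The latter are isometries. The product of the norms of the former is bounded in terms of the length of $u$ along $\gamma$.

By the ultrametric inequality, $H^\pm_n(\gamma)$ therefore changes by $O(\delta^n)$ if we change the subdivision or the intermediate indices, or pass from $n$ to $n+1$. By Lemma~\ref{lem:Y}, the same holds if we move $\gamma$ in a subanalytic homotopy. The limits $H^\pm(\gamma)$ thus define two $G(R)$-local systems. At $t=1$ they specialize to the one given by $\rho$, and
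\[
B_{z'}H^-(\gamma)=H^+(\gamma)B_z .
\]
Since $h^\pm$ has bounded variation along $\gamma$, \eqref{eq:type} shows that the exponents of $t$ in $H_n^+(\gamma)$ are bounded below, uniformly in $n$. Likewise those in $H_n^-(\gamma)$ are bounded above.

\medskip
{\it Algebraicity.} Let $z$ be $z_0$ or a point of some $\varpi^{-1}Z_j$. There is a Birkhoff factorization $B_z=B_z^+(B_z^-)^{-1}$ in $G(R)$ such that $t^{h^0}B^\pm_zt^{-h^0}$ has only exponents of sign $\pm$ or zero. Indeed, write $B_z=\Exp(w)$ and split $w=w^++w^-$ according to these signs. Then $\Exp(w^+)^{-1}B_z\Exp(w^-)^{-1}$ is within $\|w\|_z^2$ of $1$, and we iterate. For a path between two such points put
\[
H(\gamma)=(B^+_{z'})^{-1}H^+(\gamma)B^+_z=(B^-_{z'})^{-1}H^-(\gamma)B^-_z .
\]
Its exponents are bounded on both sides, so it is a Laurent polynomial. The loops at $z_0$ give $\rho_t:\Gamma\to G(K[t,t^{-1}])$. After conjugation by a constant, $\rho_1=\rho$.

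\medskip
{\it The subgroups $\Gamma_j$.} Let $\gamma$ be a loop in $\varpi^{-1}Z_j$. Along $\gamma$, the function $h^0$ is constant in each chart, and the $g^\pm_{ij}$ satisfy \eqref{eq:type} for $h^0$. The two expressions for $H(\gamma)$ show that all exponents of $t^{h^0}H(\gamma)t^{-h^0}$ are both $\ge0$ and $\le0$. Their vanishing, for all such $\gamma$, is a system of linear equations with integer coefficients on $h^0\in\fa_y$. It thus has a rational solution $\lambda$, and then $H(\gamma)=t^{-\lambda}\,H(\gamma)|_{t=1}\,t^{\lambda}$. Hence $\rho_t|_{\Gamma_j}$ is conjugate to $\rho|_{\Gamma_j}$ over $K[t^{\pm1/k}]$ for some $k$.

\medskip
{\it The estimate.} Since $|t_0|<1$, the elements $g^+_{ij}$, $H^+(\gamma)$ and $B^+_{z_0}$ can be evaluated at $t_0$, and $H^+_n(\gamma)(t_0)$ converges to $H^+(\gamma)(t_0)$. In each chart, define a new norm by $\|\sum w_\mu\|'=\max|t_0|^{\mu(h^+)}\|w_\mu\|$, where $w_\mu\in V_\mu\otimes\bar K$. By \eqref{eq:type}, the $g^+_{ij}(t_0)$ have norm at most $1$ for the new norms. Along $\gamma\in S$, property (A2) gives
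\[
-d\log\|w_\mu\|'=\mu(\re y+\kappa\,dh^0),\qquad\kappa=-\log|t_0| .
\]
So $\|H^+(\gamma)(t_0)\|'\le1+\epsilon$ by \eqref{eq:short}. As $\rho_{t_0}(\gamma)$ is conjugate to $H^+(\gamma)(t_0)$, its eigenvalues satisfy the required bound. Replacing $t$ by a power, and $t_0$ by a root, finishes the proof for semisimple $G$.

\medskip
{\it Reductive groups.} Apply the above to the adjoint group, and consider the central isogeny $G\to G^{\rm ad}\times G/[G,G]$, of degree $k$. After the substitution $t\mapsto t^k$, a morphism from $\G_m$ to the target lifts to $G$, uniquely once its value at $1$ is prescribed. We lift the pair consisting of the adjoint family and $\rho^{\rm ab}$ so that its value at $1$ is $\rho$. We normalize the elements which conjugate the restrictions to the $\Gamma_j$ to be $1$ at $t=1$, and lift them likewise. By uniqueness, the result is a $\G_m$-family through $\rho$. Every weight of $G$ is a rational combination of roots and characters of $G$, and $\rho^{\rm ab}$ is bounded. So the estimate follows from the one for $G^{\rm ad}$ with a smaller $\epsilon$.
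\end{proof}

\section{Proof of Theorems~\ref{thm:int} and \ref{thm:all}}

We use two classical results. The first follows from Shirshov's theorem \cite[\S13.8]{MR87}. A finitely generated group has a finite subset $S$ with the following property. If, in a representation of rank $r$ over a field, the elements of $S$ act with eigenvalues integral over a subring $A$, then the image of the group spans a finite $A$-module. In particular the representation is integral over $A$, and it is bounded if $A$ is the ring of integers of a $p$-adic field. As $\Gamma$ and the $\Gamma_j$ are finitely generated, the hypotheses of Theorem~\ref{thm:all} hold for a finitely generated subring of $A$. So we may assume that $A$ is finitely generated.

The second is Rumely's theorem \cite{Rum86}, in the form given in \cite{MB89}. Let $\mathcal O$ be a ring of $\Sigma$-integers in a number field. An irreducible separated $\mathcal O$-scheme of finite type, which surjects onto ${\rm Spec}\,\mathcal O$ and has geometrically irreducible generic fibre, has a point over the integral closure of $\mathcal O$ in $\bar\Q$.

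\begin{proof}[Proof of Theorem~\ref{thm:all}]
1) Let $x$ be an eigenvalue of some $\rho(\gamma)$ which is not integral over $A$. Then $x^{-1}$ is not a unit in $A'=A[x^{-1}]$. Choose a maximal ideal containing it, of residue characteristic $p$. Since $A'$ is flat and of finite type over $\Z$, there is a homomorphism $A'\to\bar\Z_p$ sending $x^{-1}$ to a non-unit.

Such homomorphisms form a $p$-adically open subset of $({\rm Spec}\,A')(\bar\Q_p)$. This subset contains a smooth point, defined over a finite extension $K$ of $\Q_p$. By Baire's theorem, a neighbourhood of this $K$-point is not covered by the zero sets of the countably many non-zero elements of $A'$. So the homomorphism can be taken injective. After enlarging $K$, it extends to an embedding into $K$ of a finitely generated field $F\subset\C$ over which $\rho$ is defined.

Over $K$, the representations $\rho^{\rm ab}$ and $\rho|_{\Gamma_j}$ are bounded, and $|x|>1$. Apply Theorem~\ref{thm:padic} with $S=\{\gamma\}$ and $1+\epsilon<|x|$. Then the characteristic polynomial of $\rho_t(\gamma)$ is not constant. An $F$-isomorphism $\bar K\cong\C$ gives the required family.

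2) Let $\mathcal R$ be the variety of representations whose quotient is $\sM(\rho)$. It is defined over $\bar\Q$. Let $U\subset\mathcal R$ be a non-empty open subset which is defined over $\bar\Q$ and meets only one irreducible component. It suffices to find an integral point in $U$.

Take $S\subset\Gamma$ as in Shirshov's theorem. Let $c$ be the map from representations to an affine space given by the coefficients of the characteristic polynomials of the elements of $S$. Let $C$ be the closure of $c(U)$, and $C^\circ\subset c(U)$ a dense open subset of $C$. Choose a number field $L\supset A$ over which these objects and a point $\rho'\in U$ are defined. The integral closure $\mathcal O$ of $A$ in $L$ is a ring of $\Sigma$-integers. Let $\mathcal C$ be the closure of $C$ in the affine space over $\mathcal O$.

Suppose that the fibre of $\mathcal C$ at a prime $v$ of $\mathcal O$, dividing $p$, is empty. Then $pQ=1$ on $C$ for some polynomial $Q$ with $v$-integral coefficients. Apply Theorem~\ref{thm:padic} to $\rho'$ over $L_v$. The family $\rho'_t$ lies in $U$ for almost all $t$, so $c(\rho'_{t_0})\in C$. The coordinates of this point have absolute value at most $(1+\epsilon)^r$. For small $\epsilon$ this contradicts $pQ=1$.

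Hence all fibres of $\mathcal C$ are non-empty. By flatness they have dimension $\dim C$, so they stay non-empty when we remove the closure of $C\setminus C^\circ$. Rumely's theorem gives a point of $C^\circ$ whose coordinates are integral over $A$. By the choice of $S$, any preimage of it in $U$ is integral over $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Irreducibility is an open condition. So a $\G_m$-family through $\rho$ defines a morphism from a Zariski neighbourhood of $1\in\G_m$ to $\sM(\rho)$. If $\rho$ is rigid, this morphism is constant, and so is the character of the family. We conclude by Theorem~\ref{thm:all}~1).
\end{proof}

\begin{corollary}\label{cor:normal}
Let $X_0$ be a normal connected quasiprojective variety, $X\to X_0$ a projective resolution, and $\bar X$ a smooth projective compactification of $X$ with strict normal crossings boundary $D$. Theorems~\ref{thm:int} and \ref{thm:all} hold for representations of $\pi_1(X_0)$, with the local monodromies taken around the components of $D$.
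\end{corollary}

\begin{proof}
The resolution is proper with connected fibres. So a covering of $X$ descends to $X_0$ if and only if it is trivial on all fibres. Hence $\pi_1(X_0)$ is the quotient of $\Gamma$ by the normal subgroup generated by the fundamental groups of the fibres. Since $\pi_1(X_0)$ is finitely presented, finitely many fibres suffice. We add them to the $Z_j$ of the standard case.
\end{proof}

\begin{remark}
Every positive dimensional component of $\sM(\rho)$ is uniruled. Indeed, take $A$ countable such that $\rho^{\rm ab}$ and the $\rho|_{\Gamma_j}$ are integral over it. The character is not constant on the component \cite{Vin96}, so a very general point is not integral over $A$. By Theorem~\ref{thm:all}~1), it lies on a rational curve.
\end{remark}

\begin{remark}\label{rmk:CL}
The relative character varieties of \cite{CL25} also contain reducible points, and their $\bar\Z$-points are Zariski dense as well. Let $\rho$ be completely reducible and defined over $\bar\Q$, with the $\rho|_{\Gamma_j}$ integral over $\Z$. It is irreducible in some Levi subgroup $G'$. Consider its twists $\chi\rho$ by the homomorphisms $\chi$ from $\Gamma$ to the connected centre of $G'$ which are trivial on the $\Gamma_j$. Since $\bar\Q^\times/\bar\Z^\times$ is a $\Q$-vector space, one of these twists has integral abelianization in $G'$. So do its twists by torsion homomorphisms, and these are Zariski dense among all twists. By Theorem~\ref{thm:all}~2) for $G'$, the representation $\rho$ lies in the closure of the integral representations with the same local conjugacy classes.
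\end{remark}

\end{document}
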